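\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bk}{\breve k}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Fb}{\overline{\mathbb F}_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\BH}{\mathbb H}
\newcommand{\BI}{\mathbb I}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
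\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fy}{\mathfrak y}
\newcommand{\fP}{\mathfrak P}
\newcommand{\sL}{\mathsf L}
\newcommand{\sU}{\mathsf U}
\newcommand{\tL}{\widetilde{\mathsf L}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\cind}{\operatorname{c-ind}}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Deligne--Lusztig spaces for ramified tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group over a non-Archimedean local field $k$ of odd residue characteristic, and let $T$ be a tamely ramified elliptic maximal torus. We attach to $T$ a single space with an action of $G(k)\times T(k)$, defined by a Lang-type equation in which no character of $T(k)$ occurs. We compute its homology in every degree, for every Howe factorizable character and every size of the residue field. Each regular supercuspidal representation attached to $T$ is a weight space, concentrated in one degree. If $p$ does not divide the order of the Weyl group, finitely many of these spaces realize all supercuspidal representations. In characteristic zero the same equation makes sense for wildly ramified tori, and the weight spaces of sufficiently regular characters are again irreducible supercuspidal.
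\end{abstract}

\maketitle

\section{Introduction}

A Deligne--Lusztig variety \cite{DL} depends on a maximal torus of a finite reductive group, but on no character of that torus. The characters come in afterwards, when the cohomology is cut into weight spaces, and finitely many varieties account for all irreducible representations. Lusztig \cite{Lu79} proposed the same picture for a reductive group $G$ over a non-Archimedean local field $k$. Let $T$ be an unramified elliptic maximal torus, and let $U$ be the unipotent radical of a Borel subgroup containing $T$ over the completed maximal unramified extension $\bk$. Then the homology of $\{g\in G(\bk);\ g^{-1}F(g)\in U\}$ should carry characters of $T(k)$ to supercuspidal representations. For work on this space, its truncations and its variants, see \cite{Lu04,Bo,CS,CI,Iv23,Ni,CO,LNY}.

A ramified torus need not lie in any Borel subgroup over $\bk$. Substitutes were proposed by Stasinski \cite{St} for $\mathrm{GL}_n$ and $\mathrm{SL}_n$, and by Ivanov \cite{Iv18,Iv20} for $\mathrm{GL}_2$. Recently Ivanov and Nie \cite{IN} treated tame tori in general groups. Their variety is built inside Yu's subgroup for a given character, so it changes with the depths and the twisted Levi subgroups in the Howe factorization of that character. There is a reason for this. If a root $\alpha$ is conjugate to $-\alpha$ under inertia, then the sum of the root spaces in its orbit is irreducible under $T$ over $\bk$. It has no $T$-stable ``half'' that could play the role of $U$. The available Lagrangians are lattices, and their size is dictated by the depth of the character.

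In this paper we remove the dependence on the character. We construct one space for each torus and prove that its weight spaces are the expected representations. In characteristic zero the construction also applies to wildly ramified tori.

\subsection{The construction and main results}
The residue field $\Fq$ of $k$ has odd characteristic $p$ throughout. We write $G$ and $T$ also for their groups of $\bk$-points, so that $G(k)=G^F$. Let $T$ be an elliptic maximal torus with root system $\Phi$.

Suppose first that $T$ is tamely ramified. Let $E/\bk$ be its splitting field, of degree $e$, let $N$ be the norm of $E/\bk$, and let $x$ be the point of the building attached to $T$. We choose a polarization of $\Phi$ (\S\ref{ss:pol}). It determines a group $\CI$ between $G_{x,0+}$ and $G_{x,0}$, and lattices $\fy_\alpha\subseteq\fg_{-\alpha}(E)^{\otimes2}$, with product $\fy$. Over $E$, each $h\in\CI$ factors uniquely as
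\[
h=\prod_{\alpha\in\Phi}u_\alpha(h_\alpha)\cdot a(h),\qquad h_\alpha\in\fg_\alpha(E),\quad a(h)\in T(E)_{0+}.
\]
We put $t(h)=N(a(h))^{1/e}\in T_{0+}$ and define
\begin{equation}\label{eq:intro}
X_T=\Big\{(g,y)\in G\times\fy;\ h:=g^{-1}F(g)\in\CI,\ \ t(h)\prod_{\alpha\in\Phi}N\alpha^\vee(1+y_\alpha h_\alpha^2)=1\Big\}.
\end{equation}
The group $G^F$ acts on the left and $T^F$ acts on the right. For a smooth character $\theta$ of $T^F$, the $\theta$-weight spaces $H_i(X_T)_\theta$ of the $\ell$-adic homology are smooth representations of $G^F$.

Let $\theta$ have a Howe factorization $(G^i,\phi_i)_{i=-1}^d$, normalized as in \S\ref{ss:howe}. Every $\theta$ has one if $p$ does not divide the order of the absolute Weyl group. We attach to it:
\begin{itemize}
\item Yu's group $\CK$ and his Weil--Heisenberg representation $\kappa$ of $T^F\CK^F$;
\item a classical Deligne--Lusztig variety $Y$ for the reductive quotient of $G^0$ at $x$, extended by $T^F$;
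\item the quadratic character $\varepsilon=\prod_i\epsilon^{G^i/G^{i-1}}_{\sharp,x}$ of \cite[Definition 3.1]{FKS};
\item an integer $n(\theta)\ge0$, given explicitly in \eqref{eq:n}.
\end{itemize}

\begin{theorem}\label{main-1}
Let $T$ be tamely ramified and let $\theta$ admit a Howe factorization. For every $i$,
\[
H_i(X_T)_\theta\ \cong\ \cind_{T^F\CK^F}^{G^F}\big(\kappa\otimes H_{i-n(\theta)}(Y)_{\phi_{-1}\varepsilon}\big).
\]
\end{theorem}

There is no condition on $q$, and $T$ need not be maximally unramified in $G^0$.

If $k$ has characteristic zero, we can take the coordinates $h_\alpha$ and $t(h)$ from the exponential map instead. The equation \eqref{eq:intro} then defines a space $X_T$ for every elliptic maximal torus (\S\ref{sec:space}). Let $r_\alpha$ be the depth of $\theta\circ N_{K_\alpha/k}\circ\alpha^\vee$, where $K_\alpha$ is the field of definition of $\alpha$.

\begin{theorem}\label{main-2}
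Let $k$ have characteristic zero, and let $T$ be any elliptic maximal torus, possibly wildly ramified. There is a constant $R$ with the following property. If $r_\alpha\ge R$ for all $\alpha\in\Phi$, then $H_i(X_T)_\theta$ vanishes for $i\ne n(\theta)$ and is an irreducible supercuspidal representation for $i=n(\theta)$. Two such characters give isomorphic representations if and only if they are conjugate under $N_G(T)^F$.
\end{theorem}

\begin{remark}
If $T$ is unramified and the polarization consists of the roots of $U$, then Lusztig's deep level variety is the closed subset of \eqref{eq:intro} on which $g\in G_{x,0}$, $h\in U$ and $y=0$. So $X_T$ is larger than Lusztig's space, and our theorems make no claim about the latter. We do not treat $p=2$, or wild tori in positive characteristic.
\end{remark}

\subsection{The application}
Let $\pi_{(T,\theta)}$ be the regular supercuspidal representation that Kaletha \cite[\S3.7]{Ka} attaches to a tame elliptic regular pair through Yu's original construction.

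\begin{corollary}\label{app-1}
Let $(T,\theta)$ be a tame elliptic regular pair admitting a Howe factorization. Then $H_i(X_T)_\theta$ is nonzero for exactly one $i$, and for this $i$ it is isomorphic to $\pi_{(T,\theta\varepsilon)}$.
\end{corollary}

\begin{corollary}\label{app-2}
Suppose that $G$ splits over a tame extension and that $p$ does not divide the order of its absolute Weyl group. Let $T$ run over representatives of the finitely many conjugacy classes of tame elliptic maximal tori. Then every irreducible supercuspidal representation of $G^F$ is a direct summand of some $H_i(X_T)_\theta$.
\end{corollary}

\begin{remark}
The closest earlier results are \cite[Theorems 1.3 and 1.5, Proposition 1.6]{IN}. They concern varieties that depend on the character, assume that $q$ is large, and identify the alternating sum of the cohomology groups.
\end{remark}

\subsection{The strategy}
The new ingredient is the variable $y$. Fix $g$ and let $y_\alpha$ vary. Then $1+y_\alpha h_\alpha^2$ sweeps out the group of principal units whose level is twice the depth of $h_\alpha$. The local system of $\theta$ has no cohomology on this group unless it is trivial there, that is, unless $h_\alpha$ has depth at least about $r_\alpha/2$. So integration over $y$ confines $g^{-1}F(g)$ to a Lagrangian subgroup $\CJ$ of Yu's group. Each character finds its own Lagrangian inside one fixed space. Vanishing along affine fibres is a familiar tool in this subject, see \cite[Proposition 2.10]{Bo}. Here the fibres are put into the definition for this purpose.

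What remains is a variety in an extension of a reductive group by a Heisenberg group. For tame $T$ that is maximally unramified in $G^0$, it is essentially the variety of \cite{IN}, where the use of Lagrangians is credited to Xinwen Zhu. Deligne--Lusztig constructions for Heisenberg groups are also studied by Takaya \cite{Ta}. We need the cohomology of this variety in each degree and for all $q$, and we give a direct argument. The variety fibres over $Y$, and the cohomology of the fibres is the Weil representation tensored with a rank one sheaf. The geometric theory of the Weil representation \cite{Ly,GH} suggests that this sheaf has small order. We show by doubling that its fourth power is trivial, which forces it to be constant.

For wild tori, irreducibility is proved by the orbit method, in the manner of Howe \cite{Ho}.

\subsection{The outline}
Notation is fixed in \S\ref{sec:prelim}, and the spaces are defined in \S\ref{sec:space}. The integration over $y$ is carried out in \S\ref{sec:loc}, and the Heisenberg computation in \S\ref{sec:conc}. We prove Theorem \ref{main-1} in \S\ref{sec:tame}, its corollaries in \S\ref{sec:sc}, and Theorem \ref{main-2} in \S\ref{sec:wild}.

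\section{Preliminaries}\label{sec:prelim}

Let $\varpi$ be a uniformizer of $k$, let $\val(\varpi)=1$, and let $\CO$ be the ring of integers of $\bk$. The group $G$ is connected and reductive, with Lie algebra $\fg$.

\subsection{Homology and local systems}
Schemes over $\Fb$ are taken to be perfect. A variety is a disjoint union of perfections of separated schemes of finite type. Bounded subgroups of $G$ are regarded as pro-algebraic groups through the positive loop functor, as in \cite[\S2]{IN}. Fix $\ell\ne p$. We ignore Tate twists.

For a smooth variety $S$ of pure dimension and a local system $\mathcal F$ on it, put
\[
H_i(S,\mathcal F)=H_c^{2\dim S-i}(S,\mathcal F).
\]
Automorphisms act by push-forward. These groups do not change if $S$ is replaced by a torsor over $S$ under a connected unipotent group. For a right $T^F$-module $M$ we put $M_\theta=M\otimes_{T^F}\theta$. The $\chi$-isotypic part for a finite abelian group is denoted by $[\chi]$.

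Let $A$ be a connected commutative group over $\Fq$ and $\chi$ a character of $A^F$. Let $\CL_\chi$ be the $\chi$-part of the direct image of $\Ql$ under the Lang map. It is a multiplicative local system of rank one. For a homomorphism $f\colon B\to A$ of connected commutative groups, we use two standard facts.
\begin{enumerate}
\item[(L1)] If $f^*\CL_\chi$ is nontrivial, then $H_c^*(B,f^*\CL_\chi)=0$.
\item[(L2)] If $f$ is defined over $\mathbb F_{q^n}$, then $f^*\CL_\chi$ is trivial if and only if the composite of $f$, the norm $A^{F^n}\to A^F$ and $\chi$ is trivial on $B^{F^n}$.
\end{enumerate}

\subsection{Roots and depths}
Let $K/k$ be the splitting field of $T$. Put $E=K\bk$ and $I=\Gal(E/\bk)$. As $T$ is elliptic, its apartment in the reduced building of $G$ over $K$ contains a unique Galois fixed point $x$, and $\val\alpha(s)=0$ for $\alpha\in\Phi$ and $s\in T^F$.

The Moy--Prasad filtration at $x$ defines a depth function $\dep$ on $\fg(E)$. It is invariant under the Galois group and under $T^F$. The depth of an element is the least depth of its components in $\ft$ and in the root spaces $\fg_\alpha$, and $\dep[v,w]\ge\dep v+\dep w$.

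Put $H_\alpha=d\alpha^\vee(1)$. For $v\in\fg_\alpha(E)$ and $w\in\fg_{-\alpha}(E)$, define $vw\in E$ by $[v,w]=(vw)H_\alpha$. Then $\val(vw)=\dep v+\dep w$. In the same way, $y\in\fg_{-\alpha}(E)^{\otimes2}$ has a depth, and $yv^2$ is an element of $E$ of valuation $\dep y+2\dep v$. We write $u_\alpha\colon\fg_\alpha\to G_E$ for the canonical parametrization of the root subgroup. For a field $E'$, we write $E'^\times_s$ and $E'^\times_{s+}$ for the groups of elements $1+z$ with $\val z\ge s>0$ and $\val z>s\ge0$ respectively.

\subsection{Polarizations}\label{ss:pol}
The letter $C$ denotes an $I$-orbit in $\Phi$. The Frobenius permutes these orbits. Choose $\lambda\in X_*(T)^I$ orthogonal to as few roots as possible. If $C=-C$, then $C$ is orthogonal to $\lambda$. Choose an $I$-stable subset $\Phi_+\subseteq\Phi$ that contains
\begin{itemize}
\item every root $\alpha$ with $\langle\alpha,\lambda\rangle>0$;
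\item exactly one of $C$ and $-C$ whenever $C\neq-C$;
\item no orbit with $C=-C$.
\end{itemize}
We call $(\lambda,\Phi_+)$ a polarization. It need not be stable under $F$.

\section{Deligne--Lusztig construction for a ramified torus}\label{sec:space}

\subsection{Two charts}\label{ss:charts}
We use one of the following two systems of coordinates. Each consists of groups $T^+\subseteq\CI\subseteq\CG$, a filtration $\CG_{r+}$ of $\CG$, fields $K_\alpha$ and $E_\alpha=K_\alpha\bk$, and maps $h\mapsto h_\alpha\in\fg_\alpha(E_\alpha)$ and $h\mapsto t(h)\in T^+$ on $\CI$.

\smallskip
\emph{The tame chart.} Suppose that $K/k$ is tame, and put $e=|I|$. Let $\CG=G_{x,0}$, $\CG_{r+}=G_{x,r+}$, $T^+=T_{0+}$ and $K_\alpha=K$. Let ${}^E\CI$ be generated by $G(E)_{x,0+}$ and the elements $u_\alpha(v)$ with $\langle\alpha,\lambda\rangle>0$ and $\dep v\ge0$. Put $\CI=({}^E\CI)^I$.

The group ${}^E\CI$ is attached to a concave function which is positive at $0$. Such a group is the direct product, as a set and in any order, of its intersections with the root subgroups and with $T(E)$ \cite[6.4.48]{BT}. Fix an order on $\Phi$, and write $h\in\CI$ as $\prod_\alpha u_\alpha(h_\alpha)\cdot a(h)$. Put $t(h)=N_{E/\bk}(a(h))^{1/e}$. The root is taken in $T_{0+}$, where it exists and is unique because $p\nmid e$.

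\smallskip
\emph{The exponential chart.} Suppose that $k$ has characteristic zero. Let $\fg_s$ and $\ft_s$ be the sets of elements of depth $\ge s$ in $\fg(\bk)$ and $\ft(\bk)$, and define $\fg_{s+}$ similarly. Fix $c>2\val(p)$ so large that the exponential is defined and injective in depth $\ge c$ and obeys the Campbell--Hausdorff formula there. Let $\CG=\CI=\exp\fg_c$, $\CG_{r+}=\exp\fg_{r+}$ and $T^+=\exp\ft_c$. Let $K_\alpha$ be the field of definition of $\alpha$.

Let $\ft^\perp\subseteq\fg(\bk)$ be the set of elements with no component in $\ft$. Then $\fg_s=\ft_s\oplus(\fg_s\cap\ft^\perp)$. By successive approximation, each $h\in\CI$ is uniquely a product $\exp(v)\,t(h)$ with $v\in\fg_c\cap\ft^\perp$ and $t(h)\in T^+$. Let $h_\alpha$ be the component of $v$ in $\fg_\alpha$.

\smallskip
In both charts the groups $\CG,\CG_{r+},\CI,T^+$ are connected and normalized by $T^F$, and all except possibly $\CI$ are $F$-stable. Modulo depth $>r$, the coordinates $h_\alpha$ and $t(h)$ are morphisms on $\CI/\CG_{r+}$. Moreover,
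\begin{equation}\label{eq:equiv}
(s^{-1}hss')_\alpha=\alpha(s)^{-1}h_\alpha,\qquad t(s^{-1}hss')=t(h)s'\qquad(s\in T^FT^+,\ s'\in T^+).
\end{equation}

\subsection{The space}
Let $\fy_\alpha\subseteq\fg_{-\alpha}(E_\alpha)^{\otimes2}$ be the lattice of elements of depth $>0$ if $\alpha\in\Phi_+$, and of depth $\ge0$ otherwise. Put $\fy=\prod_\alpha\fy_\alpha$ and $N_\alpha=N_{E_\alpha/\bk}\circ\alpha^\vee$. For $h\in\CI$ and $y\in\fy$, each $y_\alpha h_\alpha^2$ has positive valuation, and this valuation is at least $2c$ in the exponential chart. So we can define
\[
\mu(h,y)=t(h)\prod_{\alpha\in\Phi}N_\alpha(1+y_\alpha h_\alpha^2)\in T^+.
\]
Put
\[
\widehat X=\{(g,y)\in G\times\fy;\ g^{-1}F(g)\in\CI\}.
\]
We regard $\mu$ as a function on $\widehat X$ through $h=g^{-1}F(g)$, and define $X_T=X=\mu^{-1}(1)$.

The group $G^F$ acts on $\widehat X$ by left multiplication on $g$. The group $T^FT^+$ acts on the right by $(g,y)s=(gs,(\alpha(s)^2y_\alpha)_\alpha)$. By \eqref{eq:equiv},
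\begin{equation}\label{eq:mu}
\mu((g,y)s)=\mu(g,y)\,s^{-1}F(s).
\end{equation}
Hence $G^F\times T^F$ acts on $X$.

For large $r$, let $\fy_r$ be the quotient of $\fy$ by the elements of depth $>r$, and put $T^+_r=T^+/(T^+\cap\CG_{r+})$. The same formulas define
\[
\widehat X_r\subseteq G/\CG_{r+}\times\fy_r,\qquad \mu\colon\widehat X_r\to T_r^+,\qquad X_r=\mu^{-1}(1).
\]
By Lang's theorem every $g$ that occurs lies in $G^F\CG$. So $\widehat X_r$ is a disjoint union of translates of a finite \'etale cover of $\CI/\CG_{r+}\times\fy_r$. Likewise $X_r$ is \'etale over the set of solutions of $\mu(h,y)=1$, which is isomorphic to $\CI/T^+\CG_{r+}\times\fy_r$ by \eqref{eq:equiv}. Thus both are smooth varieties of pure dimension.

\subsection{Weight spaces}
Let $\theta$ be a smooth character of $T^F$, and let $\chi$ be its restriction to $(T^+)^F$. Take $r$ so large that $\chi$ factors through $(T_r^+)^F$.

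\begin{lemma}\label{lem:weight}
There is a $G^F\times T^F$-equivariant isomorphism
\[
H_i(X_r)[\chi]\cong H_i(\widehat X_r,\mu^*\CL_\chi^{-1}).
\]
Consequently $H_i(X_r)_\theta$ is independent of $r$, up to canonical isomorphism.
\end{lemma}

\begin{proof}
By \eqref{eq:mu}, the action map $X_r\times T_r^+\to\widehat X_r$ is the pull-back of the Lang covering along $\mu$. It is equivariant if $G^F\times T^F$ acts on the source through the first factor. The deck transformation attached to $b\in(T_r^+)^F$ is $(z,s)\mapsto(zb^{-1},bs)$. As $T_r^+$ is connected and unipotent, the homology of the source is that of $X_r$, and translations of $T_r^+$ act trivially on it. This gives the isomorphism.

For $r'\ge r$, the map $\widehat X_{r'}\to\widehat X_r$ is a torsor under a connected unipotent group, and $\mu^*\CL_\chi^{-1}$ is pulled back along it. This gives the last assertion.
\end{proof}

Following \cite{Lu79}, we define $H_i(X)_\theta$ to be this common value.

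\section{A localization theorem}\label{sec:loc}

Keep $\theta$ and $\chi$ as above. Let $r_\alpha\ge0$ be the depth of the character $\theta\circ N_{K_\alpha/k}\circ\alpha^\vee$ of $K_\alpha^\times$. It lies in $\val(E_\alpha^\times)$, and it is unchanged if $\alpha$ is replaced by $-\alpha$ or by a Galois conjugate. Define
\begin{equation}\label{eq:J}
\CJ=\{h\in\CI;\ 2\dep h_\alpha\ge r_\alpha\text{ for }\alpha\in\Phi_+,\quad 2\dep h_\alpha>r_\alpha\text{ for }\alpha\notin\Phi_+\}.
\end{equation}
For large $r$ this is a union of cosets of $\CG_{r+}$. Let $\widehat X'_r\subseteq\widehat X_r$ be the closed subset on which $g^{-1}F(g)\in\CJ$.

\begin{proposition}\label{prop:vanish}
For large $r$ we have $H_c^*(\widehat X_r\smallsetminus\widehat X'_r,\mu^*\CL_\chi^{-1})=0$.
\end{proposition}

\begin{proof}
By proper base change for the projection $(g,y)\mapsto g$, it suffices to show that $H_c^*(\fy_r,\mu(h,\cdot)^*\CL_\chi^{-1})=0$ for each $h\in\CI\smallsetminus\CJ$. Since $\CL_\chi$ is multiplicative, this sheaf is an external tensor product over the roots. By the K\"unneth formula it is enough to treat one root $\alpha$ for which the inequality in \eqref{eq:J} fails.

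Put $s=2\dep h_\alpha$. The set $B=1+\fy_\alpha h_\alpha^2$ is the group $E^\times_{\alpha,s+}$ if $\alpha\in\Phi_+$, and the group $E^\times_{\alpha,s}$ otherwise. In the first case $s<r_\alpha$, and in the second $0<s\le r_\alpha$. In both cases $r_\alpha>0$ and $B\supseteq E^\times_{\alpha,r_\alpha}$.

The map $N_\alpha$ is defined over the residue field of $K_\alpha$. Its composite with the unramified norm is $N_{K_\alpha/k}\circ\alpha^\vee$. So (L2) and the definition of $r_\alpha$ show that $N_\alpha^*\CL_\chi$ is nontrivial on $B$. By (L1), neither it nor its inverse has any cohomology on $B/E^\times_{\alpha,r+}$.

Finally consider the map $y_\alpha\mapsto1+y_\alpha h_\alpha^2$ from the $\alpha$-factor of $\fy_r$ to $B/E^\times_{\alpha,r+}$. It is the composite of a surjective additive homomorphism with connected kernel and the isomorphism of varieties $z\mapsto1+z$. So it changes cohomology only by a shift.
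\end{proof}

A \emph{local model} for $\theta$ is a pair of connected $F$-stable subgroups $\CE\subseteq\CK$ of $\CG$, both normalized by $T^F$, with the following properties.
\begin{enumerate}
\item[(M1)] The set $\CJ$ is a group, and $\CE\subseteq\CJ\subseteq\CK$. The group $\CE$ is normal in $\CK$ and contains $\CG_{r+}$ for large $r$.
\item[(M2)] The group $\CT=T^+\cap\CE$ is connected and contains every $N_\alpha(E^\times_{\alpha,r_\alpha+})$, and $\chi$ is trivial on $\CT^F$.
\item[(M3)] The map $t$ induces a homomorphism $\bar t\colon\CJ/\CE\to A:=T^+/\CT$.
\end{enumerate}
Given a local model, put $\BI=\ker\bar t$ and
\[
Z=\{g\in T^F\CK/\CE;\ g^{-1}F(g)\in\BI\}.
\]
The group $T^F\CK^F$ acts on $Z$ on the left, and $T^F$ acts on the right.

\begin{theorem}\label{thm:loc}
Suppose that $\theta$ has a local model, and let $b=\dim\CI/\CJ$. Then
\[
H_i(X)_\theta\cong\cind_{T^F\CK^F}^{G^F}H_{i-2b}(Z)_\theta.
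\]
\end{theorem}

\begin{proof}
The subvariety $\widehat X'_r$ is smooth of codimension $b$. By Lemma \ref{lem:weight} and Proposition \ref{prop:vanish},
\[
H_i(X_r)[\chi]\cong H_{i-2b}(\widehat X'_r,\mu^*\CL_\chi^{-1}).
\]
If $g^{-1}F(g)\in\CJ$, then $g\in G^F\CK$ by Lang's theorem for $\CK$. Hence $\widehat X'_r$ is the disjoint union, indexed by $G^F/T^F\CK^F$, of the translates of the part $\widehat X''_r$ on which $g\in T^F\CK$. This part is stable under the right action of $T^F$.

By (M1), $\widehat X''_r$ is a torsor under $\CE/\CG_{r+}\times\fy_r$ over
\[
\widehat Z=\{g\in T^F\CK/\CE;\ g^{-1}F(g)\in\CJ/\CE\}.
\]
For $h\in\CJ$, each $1+y_\alpha h_\alpha^2$ lies in $E^\times_{\alpha,r_\alpha+}$. So (M2) and (M3) show that on $\widehat X''_r$ the function $\mu$ is congruent modulo $\CT$ to the function $\bar\mu(g)=\bar t(g^{-1}F(g))$ on $\widehat Z$. They also show that $\CL_\chi$ is pulled back from $A$. Therefore
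\[
H_j(\widehat X''_r,\mu^*\CL_\chi^{-1})\cong H_j(\widehat Z,\bar\mu^*\CL_\chi^{-1})\cong H_j(Z)[\chi].
\]
The last step is the argument of Lemma \ref{lem:weight}, applied to $Z=\bar\mu^{-1}(1)$ and the right action of $A$ on $\widehat Z$. All these isomorphisms are equivariant. Now apply $\otimes_{T^F}\theta$.
\end{proof}

\section{A concentration theorem}\label{sec:conc}

\subsection{Heisenberg groups}\label{ss:heis}
Let $A$ be a connected commutative unipotent group over $\Fq$, written additively, and let $\chi$ be a character of $A^F$. Let $V=\bigoplus_CV_C$ be an $\Fb$-vector space with an $\Fq$-structure, graded by the $I$-orbits in $\Phi$, such that $\dim V_C\le1$ and $F(V_C)=V_{F(C)}$. An element $s\in T^F$ acts on $V_C$ by the reduction $\bar\alpha(s)\in\Fb^\times$ of $\alpha(s)$, for any $\alpha\in C$.

Let $\langle\,,\rangle\colon V\times V\to A$ be an alternating, biadditive, $T^F$-invariant morphism over $\Fq$. We assume:
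\begin{enumerate}
\item[(V1)] $\langle V_C,V_{C'}\rangle=0$ unless $C'=-C$, and $V_C=0$ if $C=-C$.
\item[(V2)] For $0\ne w\in V_C$, the pull-back of $\CL_\chi$ to $V_{-C}$ along $\langle w,\cdot\rangle$ is nontrivial.
\end{enumerate}
Put
\[
V_+=\bigoplus_{C\subseteq\Phi_+}V_C,\qquad m=\dim V_+,\qquad m'=\dim V_+/(V_+\cap F^{-1}V_+).
\]
Then $V_+$ is isotropic, and for each $w\notin V_+$ the pull-back of $\CL_\chi$ to $V_+$ along $\langle w,\cdot\rangle$ is nontrivial.

Let $\BH=V\times A$, with product $(v,a)(v',a')=(v+v',a+a'+\frac12\langle v,v'\rangle)$. By (V2) and (L2), the pairing $\chi\langle\,,\rangle$ makes $V^F$ a symplectic $\mathbb F_p$-space. Let $\omega$ be the Weil--Heisenberg representation of $\BH^F\rtimes\mathrm{Sp}(V^F)$ on which $A^F$ acts by $\chi$.

Let $O$ be an orbit of the group generated by $F$ and $-1$ on $\{C;\ V_C\ne0\}$. Choose $C\in O$ and $\alpha\in C$, and let $j>0$ be minimal with $F^jC=\pm C$. We call $O$ symmetric if the sign is $-$. Let $\varepsilon_O(s)$ be the value at $\bar\alpha(s)$ of the quadratic character of $\mathbb F_{q^j}^\times$ if $O$ is not symmetric, and of the norm one subgroup of $\mathbb F_{q^{2j}}^\times$ if it is. Put $\varepsilon=\prod_O\varepsilon_O$.

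We use the following properties of $\omega$ from \cite[Theorem 2.4, Corollaries 2.5 and 4.8.1]{Ge}.
\begin{enumerate}
\item[(W1)] The representation $\omega$ of an orthogonal sum restricts to the tensor product of those of the summands.
\item[(W2)] The invariants of a Lagrangian subspace $\Delta\subseteq V^F$ form a line. The stabilizer of $\Delta$ acts on this line by the quadratic character of its determinant on $\Delta$.
\item[(W3)] The trace of $s\in T^F$ in the Weil representation of $V_O=\bigoplus_{C\in O}V_C$ is $|V_O^F|^{1/2}$ if $\bar\alpha(s)=1$. Otherwise it is $-\varepsilon_O(s)$ if $O$ is symmetric, and $\varepsilon_O(s)$ if not.
\end{enumerate}

\subsection{The concentration result}
Let $\tL$ be a group over $\Fq$ whose identity component $\sL$ is a linear algebraic group. Suppose that $\tL$ is generated by $\sL$ and the image of a homomorphism $T^F\to\tL^F$. Suppose also that the action of $T^F$ on $V$ comes from a linear action of $\tL$, defined over $\Fq$, which preserves the pairing. Let $\sU\subseteq\sL$ be a connected unipotent subgroup which is normalized by $T^F$ and stabilizes $V_+$. Put
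\[
Y=\{l\in\tL;\ l^{-1}F(l)\in\sU\},\qquad Z_V=\{(h,l)\in\BH\times Y;\ h^{-1}F(h)\in lV_+\times0\}.
\]
The group $\BH^F\rtimes\tL^F$ acts on $Z_V$ on the left. The group $T^F$ acts on the right, by $(h,l)s=(h,ls)$. Let $\pi\colon Z_V\to Y$ be the projection, and let $Z_1$ be its fibre over $1$.

\begin{theorem}\label{thm:conc}
\begin{enumerate}
\item The space $H_i(Z_1)[\chi]$ vanishes for $i\ne m'$. For $i=m'$ it is isomorphic to $\omega\otimes\varepsilon$ as a representation of $\BH^F\rtimes T^F$.
\item There is an isomorphism of $\BH^F\rtimes\tL^F$-modules
\[
H_i(Z_V)[\chi]\cong\omega\otimes H_{i-m'}(Y).
\]
Under it, the right action of $s\in T^F$ is $\varepsilon(s)$ times its right action on $H_{i-m'}(Y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the graded sheaf $\CM_V=\Hom_{\BH^F}(\omega,R^*\pi_!\Ql)$ on $Y$. It is equivariant for $\tL^F$ and $T^F$, and $R^*\pi_!\Ql[\chi]=\omega\otimes\CM_V$. All isomorphisms of sheaves below are equivariant.

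Let $V^-$ be $V$ with the pairing negated. We form $Z$ and $\CM$ in the same way for orthogonal sums of copies of $V$ and $V^-$, using the sum of the copies of $V_+$. The variety for a sum of two spaces is the fibre product over $Y$ of their varieties, divided by the antidiagonal $A^F$. By (W1) and the K\"unneth formula, $\CM$ takes sums to tensor products.

\smallskip
\emph{Step 1: $\CM_V\otimes\CM_{V^-}$ is the constant sheaf of rank one in degree $2(2m-m')$.}
Let $\Delta\subseteq V\oplus V^-$ be the diagonal. The group $\tL^F$ acts on $\Delta^F\cong V^F$ with determinant $1$. By (W2), $\CM_{V\oplus V^-}$ is therefore the $\chi$-part of the direct image with compact supports of $\Ql$ from $\Delta^F\backslash Z_{V\oplus V^-}$.

Write an element of the Heisenberg group of $V\oplus V^-$ as $h=((v,v),0)\cdot((w,0),a)$, and put $u=F(v)-v$. Then
\[
h^{-1}F(h)=\Big((u+Fw-w,\,u),\ Fa-a-\tfrac12\langle w,u\rangle+\tfrac12\langle u-w,Fw\rangle\Big).
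\]
Passing to the quotient by $\Delta^F$ replaces the coordinate $v$ by $u$. Put $\Lambda=lV_+$. If $u$ and $Fw-w$ lie in $\Lambda$, then $\langle u,Fw\rangle=\langle u,w\rangle$. So the quotient is the variety of all $(l,u,w,a)$ with $l\in Y$ and
\begin{equation}\label{eq:double}
u\in\Lambda,\qquad Fw-w\in\Lambda,\qquad Fa-a=\langle w,u\rangle+\tfrac12\langle w,Fw\rangle.
\end{equation}

On the open part where $w\notin\Lambda$, the map $u\mapsto\langle w,u\rangle$ pulls $\CL_\chi$ back to a nontrivial sheaf on $\Lambda$. By (L1), this part contributes nothing.

On the closed part, both $w$ and $Fw$ lie in $\Lambda$, and the last equation of \eqref{eq:double} becomes $a\in A^F$. Since $l^{-1}F(l)$ stabilizes $V_+$, the condition on $w$ says that $w\in l(V_+\cap F^{-1}V_+)$. So the closed part is the product of $A^F$ with a vector bundle of rank $2m-m'$ over $Y$. The groups $\tL^F$ and $T^F$ act linearly on this bundle and trivially on $A^F$. The claim follows.

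\smallskip
\emph{Step 2: $\CM_V$ is a constant sheaf of rank one in degree $2m-m'$.}
Choose $\beta,\gamma\in\mathbb F_p$ with $\beta^2+\gamma^2=-1$. The map $(v,v')\mapsto(\beta v+\gamma v',\,-\gamma v+\beta v')$ is an isometry $V^-\oplus V^-\to V\oplus V$. It commutes with $F$ and $\tL$, and it preserves $V_+\oplus V_+$. Hence $\CM_V^{\otimes2}\cong\CM_{V^-}^{\otimes2}$. By Step 1, $\CM_V^{\otimes4}$ is constant of rank one, in degree $4(2m-m')$.

It follows that each stalk of $\CM_V$ is a line in degree $2m-m'$, and that all specialization maps are isomorphisms. So $\CM_V$ is a local system. The Lang map $Y\to\sU$ is an $\tL^F$-torsor, so $\CM_V$ descends to a rank one local system on $\sU$ with trivial fourth power. As $\sU$ is an affine space and $p$ is odd, this local system is constant. Its $T^F$-equivariant structure is then given by a character.

We can read off that character at $1\in Y$. Let $\eta(s)$ be the scalar by which conjugation by $s$ acts on the stalk of $\CM_V$ at $1$. We have shown (1) with $\eta$ in place of $\varepsilon$. Since $\dim Z_V=\dim Y+m$, the Leray spectral sequence gives (2) with $\eta^{-1}$ in place of $\varepsilon$.

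\smallskip
\emph{Step 3: $\eta=\varepsilon$.}
Conjugation by $s\in T^F$ is an automorphism of $Z_1$ of order prime to $p$, and it commutes with the $p$-group $A^F$. Its fixed point set is the variety $Z_1$ for the space $V^s$. Let $m'_s$ be the number $m'$ for $V^s$. We apply the fixed point formula \cite[Theorem 3.2]{DL}, and then Step 2 for both $V$ and $V^s$. This gives
\[
(-1)^{m'}\eta(s)\tr\omega(s)=(-1)^{m'_s}|(V^s)^F|^{1/2}.
\]
The number $m'$ is a sum of contributions of the orbits $O$. The contribution of $O$ is the number of times that the sequence $C,FC,\dots,F^jC$ enters or leaves $\Phi_+$. This number is odd exactly when $O$ is symmetric. So (W1) and (W3) give
\[
\tr\omega(s)=(-1)^{m'-m'_s}\varepsilon(s)|(V^s)^F|^{1/2}.
\]
Comparing the two formulas, we get $\eta=\varepsilon$.
\end{proof}

In the two cases treated below, the local model of $\theta$ will supply data as in \S\ref{ss:heis}, and we put
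\begin{equation}\label{eq:n}
n(\theta)=2\dim\CI/\CJ+m'.
\end{equation}

\section{Tamely ramified tori}\label{sec:tame}

In this section and the next we use the tame chart.

\subsection{Howe factorizations}\label{ss:howe}
A Howe factorization of $\theta$ consists of twisted Levi subgroups $T\subseteq G^0\subsetneq\dots\subsetneq G^d=G$, characters $\phi_i$ of $G^i(k)$ for $0\le i\le d$, and a depth zero character $\phi_{-1}$ of $T^F$, such that $\theta=\prod_i\phi_i|_{T^F}$. There are real numbers $0=r_{-1}<r_0<\dots<r_{d-1}\le r_d$. For $0\le i<d$, the character $\phi_i$ is $G^{i+1}$-generic of depth $r_i$ in the sense of \cite[\S9]{Yu}, and $\phi_d$ has depth at most $r_d$.

We require $\phi_i$ to be trivial on $G^i_\der(k)_{x,0+}$. If $p\nmid|\pi_1(G_\der)|$, this follows from Kaletha's requirement that $\phi_i$ be trivial on the image of $G^i_{\rm sc}(k)$. So by \cite[Proposition 3.6.7]{Ka}, every $\theta$ has a Howe factorization when $p$ does not divide the order of the Weyl group.

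It is convenient to normalize the factorization. The subgroup of $E^\times$ generated by an $e$th root of $\varpi$ and the roots of unity of order prime to $p$ is a Galois stable complement to $E^\times_{0+}$. Hence every torus $D$ split by $K$ has a functorial, Galois equivariant projection $D(E)\to D(E)_{0+}$. For $D^i=G^i/G^i_\der$ we obtain a homomorphism
\[
\delta_i\colon G^i(E)\to D^i(E)_{0+}.
\]
The restriction of $\phi_i$ to $G^i(k)_{x,0+}$ comes from a character of $D^i(k)_{0+}$. We replace $\phi_i$ by the composite of this character with $\delta_i$, and adjust $\phi_{-1}$ accordingly. This changes each $\phi_i$ by a character of depth zero. It is a refactorization, so it does not affect the representations produced by Yu's construction \cite[\S4.3]{HM}. From now on, $\phi_i$ factors through $\delta_i$.

Put $L=G^0$, with root system $\Phi_L$. By genericity, $r_\alpha=r_{i-1}$ if $\alpha$ is a root of $G^i$ but not of $G^{i-1}$, and $r_\alpha=0$ for $\alpha\in\Phi_L$. In particular,
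\begin{equation}\label{eq:ultra}
r_\gamma\le\max(r_\alpha,r_\beta)\quad\text{for every root $\gamma$ in the span of $\alpha$ and $\beta$.}
\end{equation}

\subsection{Yu's groups}
We recall the groups of \cite[\S3]{Yu}, in the form used in \cite[\S\S2.4--3.1]{IN}. Put $T^i=T\cap G^i_\der$ and
\[
{}^E\CT=T(E)_{r_d+}\prod_{i=0}^dT^i(E)_{r_{i-1}+},\qquad {}^E\!A=T(E)_{0+}/{}^E\CT.
\]
Let ${}^E\CH$ be generated by $L(E)_{x,0+}$ and the $u_\alpha(v)$ with $\alpha\notin\Phi_L$ and $2\dep v\ge r_\alpha$. Let ${}^E\CE$ be generated by ${}^E\CT$ and the $u_\alpha(v)$ with $\alpha\in\Phi$ and $2\dep v>r_\alpha$. Put ${}^E\CK=L(E)_{x,0}\,{}^E\CH$.

We have $\alpha^\vee(E^\times_{r_\alpha+})\subseteq{}^E\CT$ for all $\alpha$. Together with \eqref{eq:ultra} and Chevalley's commutator relations, this shows that ${}^E\CE$ is normal in $T^F\,{}^E\CK$ and meets $T(E)$ in ${}^E\CT$. It also shows that ${}^E\BH={}^E\CH/{}^E\CE$ is an extension
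\[
0\to{}^E\!A\to{}^E\BH\to{}^EV=\bigoplus_{\alpha\notin\Phi_L}{}^EV_\alpha\to0,
\]
in which $T^F\,{}^E\CK$ centralizes ${}^E\!A$. Here ${}^EV_\alpha$ is the graded piece of $\fg_\alpha(E)$ in depth $r_\alpha/2$. The commutator pairing of ${}^EV_\alpha$ with ${}^EV_\beta$ is zero unless $\beta=-\alpha$, and in that case it is $\langle v,w\rangle=\alpha^\vee(1+vw)$.

Since $p$ is odd, $h+h'=hh'[h,h']^{-1/2}$ is a commutative group law on ${}^E\BH$. For this law, the sum of the images of the root subgroups is a Galois stable complement to ${}^E\!A$. The prime-to-$p$ torsion in the connected center of $L(E)$ acts trivially on ${}^E\!A$ and has no fixed vector in ${}^EV$. So the complement is the sum of the nontrivial eigenspaces of this torsion group, and is stable under $T^FL(E)_{x,0}$. We obtain an equivariant identification ${}^E\BH={}^EV\times{}^E\!A$, with the product of \S\ref{ss:heis}. This is Yu's special isomorphism \cite[\S\S10--11]{Yu}.

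Let $\delta\colon L(E)\to{}^E\!A$ be $\delta_0$ followed by the projection from $D^0(E)_{0+}=T(E)_{0+}/T^0(E)_{0+}$. On $L(E)_{x,0+}={}^E\CH\cap L(E)$ it agrees with the natural map to ${}^E\BH$. Hence
\[
\Pi(hl)=(\bar h\,\delta(l),\,\bar l)\qquad(h\in{}^E\CH,\ l\in T^FL(E)_{x,0})
\]
is a well defined homomorphism onto ${}^E\BH\rtimes(T^FL(E)_{x,0}/L(E)_{x,0+})$. Its kernel is ${}^E\CE$.

Let $\CH,\CE,\CT,A,V,\BH$ be the groups of $I$-invariants. As $p\nmid|I|$, taking invariants is exact on these pro-unipotent groups and preserves connectedness. Put
\[
\CK=L_{x,0}\CH,\qquad\sL=L_{x,0}/L_{x,0+},\qquad\tL=T^FL_{x,0}/L_{x,0+}.
\]
Then $\Pi$ induces an $F$-equivariant isomorphism
\begin{equation}\label{eq:Pi}
T^F\CK/\CE\cong\BH\rtimes\tL.
\end{equation}
Let $\sU\subseteq\sL$ be the unipotent radical of the parabolic subgroup defined by $\lambda$. For an orbit $C$, put $V_C=(\bigoplus_{\alpha\in C}{}^EV_\alpha)^I$, with $V_C=0$ if $C\subseteq\Phi_L$. It has dimension at most one.

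\begin{lemma}\label{lem:model}
The pair $(\CK,\CE)$ is a local model for $\theta$. Under \eqref{eq:Pi} we have $\BI=(V_+\times0)\rtimes\sU$.
\end{lemma}

\begin{proof}
Let ${}^E\CJ\subseteq{}^E\CI$ be defined by the inequalities \eqref{eq:J}, so that $\CJ=({}^E\CJ)^I$. Let ${}^EV_+$ be the sum of the ${}^EV_\alpha$ with $\alpha\in\Phi_+$, and let ${}^E\sU$ be the analogue of $\sU$ over $E$.

The space ${}^EV_+$ is isotropic. It contains all positive weight spaces of $\lambda$ and meets no negative one, so it is stable under ${}^E\sU$. Thus $({}^EV_+\times{}^E\!A)\rtimes{}^E\sU$ is a group, and its projection to ${}^E\!A$ is a homomorphism. The preimage of this group under $\Pi$ is the group attached to the concave function given by the inequalities defining ${}^E\CI$ and \eqref{eq:J}. By the uniqueness of the coordinates $h_\alpha$, this preimage is ${}^E\CJ$. Taking invariants gives (M1) and the equality $\CJ/\CE=(V_+\times A)\rtimes\sU$.

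The resulting homomorphism ${}^E\CJ\to{}^E\!A$ kills the root subgroups and is the natural map on $T(E)_{0+}$. So it sends $h$ to the class of $a(h)$. For $h\in\CJ$ this class is $I$-invariant, and therefore equals the class of $t(h)$. This gives (M3) and the description of $\BI$.

The group $\CT$ contains $N_\alpha(E^\times_{r_\alpha+})$, because ${}^E\CT$ is $I$-stable and contains $\alpha^\vee(E^\times_{r_\alpha+})$. Finally, $\delta_j(\CT)$ has depth $>r_j$: the factors $T^i$ with $i\le j$ are killed by $\delta_j$, and the other factors have depth $>r_j$. So every $\phi_j$ is trivial on $\CT^F$. This gives (M2).
\end{proof}

The next statement is close to \cite[Lemma 3.2]{IN}.

\begin{lemma}\label{lem:V}
The pairing on $V$ satisfies {\rm(V1)} and {\rm(V2)}.
\end{lemma}

\begin{proof}
The first half of (V1) is clear. Let $0\neq w\in V_C$ and $\alpha\in C$, so that $w_\alpha\ne0$. Since $r_\alpha\in\val(E^\times)$, the space ${}^EV_{-\alpha}$ is also nonzero. For $u\in{}^EV_{-\alpha}$, the element $\Tr u=\sum_{\sigma\in I}\sigma(u)$ lies in $V_{-C}$, and
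\[
\langle w,\Tr u\rangle=N_\alpha(1+w_\alpha u).
\]
The map $u\mapsto1+w_\alpha u$ is an isomorphism onto $E^\times_{r_\alpha}/E^\times_{r_\alpha+}$, on which $N_\alpha^*\CL_\chi$ is nontrivial by (L2). This proves (V2).

Suppose that $C=-C$. For $z\in\Fb$ we have $\langle w,zw\rangle=\langle zw,w\rangle=-\langle w,zw\rangle$. So the pairing vanishes on the line $V_C$, which contradicts (V2). Hence $V_C=0$ for such $C$.
\end{proof}

We are now in the situation of \S\ref{sec:conc}. The character $\varepsilon$ defined there is the product of the characters $\epsilon_{\sharp,x}^{G^i/G^{i-1}}$ of \cite[Definition 3.1]{FKS}.

Recall the definition of Yu's representation $\kappa$ from \cite[\S\S4, 11]{Yu} or \cite[\S2.5]{Fi2}. The group $\CH^F$ acts through the Heisenberg representation of $\BH^F$ with central character $\chi$. An element $l\in T^FL_{x,0}^F$ acts by $\prod_{i\ge0}\phi_i(l)$ times the Weil representation of $\Ad(l)$, formed with the special isomorphism. With our normalization, $\prod_{i\ge0}\phi_i=\chi\circ\delta$ on $L^F$. Therefore
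\begin{equation}\label{eq:kappa}
\kappa=\omega\circ\Pi\ \text{ on }T^F\CK^F,\qquad\theta=\phi_{-1}\cdot(\chi\circ\delta)\ \text{ on }T^F.
\end{equation}

\subsection{Proof of Theorem \ref{main-1}}
For $g=hl\in\BH\rtimes\tL$ we have
\[
g^{-1}F(g)=\Ad(l)^{-1}\big(h^{-1}F(h)\big)\cdot l^{-1}F(l).
\]
By Lemma \ref{lem:model}, the variety $Z$ of \S\ref{sec:loc} is thus the variety $Z_V$ of \S\ref{sec:conc}. The right action of $s\in T^F$ on $Z$ is $(h,l)\mapsto(h\delta(s),ls)$, and $\delta(s)\in A^F$ acts on the $\chi$-part of the homology by $\chi(\delta(s))$. By Theorem \ref{thm:conc}(2) and \eqref{eq:kappa},
\[
H_j(Z)_\theta\cong\kappa\otimes H_{j-m'}(Y)_{\phi_{-1}\varepsilon}.
\]
Now apply Theorem \ref{thm:loc}. \qed

\begin{remark}
Let $G=\mathrm{GL}_2$, let $T^F$ be the multiplicative group of a ramified quadratic extension, and let $r_\alpha=j+\frac12$. Then $V=0$ and $\CJ=T_{0+}G_{x,(j+1)/2}$. The weight space of $\theta$ lies in degree $2j$, and it is the familiar supercuspidal representation induced from a character of $T^FG^F_{x,(j+1)/2}$. So characters of different depths occur in different degrees of the same space.
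\end{remark}

\section{Supercuspidal representations}\label{sec:sc}

Suppose that $T$ is maximally unramified in $L$. Then the image $\mathsf T$ of $T_0$ in $\sL$ is a maximal torus, and $\mathsf T\sU$ is a Borel subgroup by the choice of $\lambda$. The variety $Y^\circ=Y\cap\sL$ is an affine space bundle over a classical Deligne--Lusztig variety of dimension $\dim\sU/(\sU\cap F\sU)$, and $Y=\tL^F\times^{\sL^F}Y^\circ$.

We also have $T^F\cap L_{x,0}=T_0^F$. So for a depth zero character $\phi$ of $T^F$, the module $H_j(Y)_\phi$ is the $\phi|_{\mathsf T^F}$-weight space of $H_j(Y^\circ)$, on which $s\in T^F$ acts by $\phi(s)\Ad(s)$. This is the extension used in \cite[\S3.4.4]{Ka}.

\begin{proof}[Proof of Corollary \ref{app-1}]
By the definition of a tame elliptic regular pair \cite[Definition 3.7.5]{Ka}, $T$ is maximally unramified in $L$, and $\theta|_{T_0^F}$ has trivial stabilizer in $N_L(T)^F/T^F$. The characters $\varepsilon$ and $\phi_i|_{T^F}$ for $i\ge0$ are invariant under $N_L(T)^F$. Hence $(T,\theta\varepsilon)$ is again a regular pair, and $\phi=\phi_{-1}\varepsilon$ restricts to a character of $\mathsf T^F$ in general position.

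For such a character, the cohomology of the classical variety is concentrated in the middle degree. This is \cite[Corollary 9.9]{DL}; see \cite[\S11]{BR} for the removal of the affineness hypothesis. Thus $H_j(Y)_\phi$ is nonzero only for $j=j_0:=\dim\sU/(\sU\cap F\sU)$.

By \cite[\S\S3.4.4 and 3.7]{Ka}, the representation $\pi_{(T,\theta\varepsilon)}$ is $\cind_{T^F\CK^F}^{G^F}(\kappa\otimes H_{j_0}(Y)_\phi)$. Theorem \ref{main-1} gives the result, in degree $n(\theta)+j_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{app-2}]
Let $\pi$ be irreducible supercuspidal. By \cite{Fi1}, it arises from a Yu datum $((G^i),x,(\phi_i),\rho)$. That is, it is compactly induced from the representation $\kappa\otimes\rho$ of $L_{[x]}^F\CK^F$, where $L_{[x]}$ is the stabilizer of $x$. Here $\rho$ is an irreducible representation of $L_{[x]}^F$ which is trivial on $L_{x,0+}^F$ and cuspidal on $\sL^F$. By \cite[Lemma 3.7.2]{Ka} and refactorization, we may assume that the $\phi_i$ are normalized as in \S\ref{ss:howe}.

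By \cite[Corollary 7.7]{DL} and cuspidality, a constituent of $\rho|_{\sL^F}$ occurs in a Deligne--Lusztig character of an elliptic maximal torus $\mathsf T$ of $\sL$. That character does not depend on the Borel subgroup. By \cite[Lemma 3.4.4]{Ka}, $\mathsf T$ comes from a maximally unramified elliptic maximal torus $T$ of $L$ whose point is $x$. This torus is tame and elliptic in $G$. After conjugation we may assume that it is one of our representatives.

For some $j$, the space
\[
\Hom_{\tL^F}(H_j(Y),\rho)=\Hom_{\sL^F}(H_j(Y^\circ),\rho)
\]
is therefore nonzero. It is finite dimensional, and the commutative group $T^F/T_{0+}^F$ acts on it. An eigenvector gives a depth zero character $\phi$ and a nonzero map $H_j(Y)_\phi\to\rho$.

The character $\varepsilon$ depends only on $T$, the groups $G^i$ and the depths $r_i$. Put $\theta=\phi\varepsilon\prod_{i\ge0}\phi_i|_{T^F}$. Theorem \ref{main-1} and Frobenius reciprocity give a nonzero map $H_{j+n(\theta)}(X_T)_\theta\to\pi$. The source has a central character, and $\pi$ is projective among smooth representations with that central character. So the map splits.
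\end{proof}

\section{Wildly ramified tori}\label{sec:wild}

In this section $k$ has characteristic zero, $T$ is any elliptic maximal torus, and we use the exponential chart. We assume that $r_\alpha\ge R$ for all $\alpha$. The constant $R\ge c$ will be enlarged several times, in a way that depends only on $G$, $T$ and $c$.

\subsection{The local model}
Fix an additive character $\psi$ of $k$ which is trivial on $\varpi\CO_k$ and nontrivial on $\CO_k$. Choose $\xi\in\ft^*(k)$ with $\theta(\exp z)=\psi(\xi(z))$ for $z\in\ft_c^F$. Extend $\xi$ to $\fg$ by zero on $\ft^\perp$.

For $z\in K_\alpha$ of valuation at least $c$, we have
\[
\theta\big(N_{K_\alpha/k}\,\alpha^\vee(\exp z)\big)=\psi\big(\Tr_{K_\alpha/k}(\xi(H_\alpha)z)\big).
\]
Hence, for a nonzero fractional ideal $\mathfrak a$ of $E_\alpha$,
\begin{equation}\label{eq:trace}
\Tr_{E_\alpha/\bk}(\xi(H_\alpha)\mathfrak a)\subseteq\varpi\CO\iff\val(\mathfrak a)>r_\alpha.
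\end{equation}
In particular $r_\alpha+\val\xi(H_\alpha)$ depends only on the field $K_\alpha$. If $\alpha+\beta$ is a root, then $H_{\alpha+\beta}$ is a rational combination of $H_\alpha$ and $H_\beta$. So there is a constant $c_0$, independent of $\theta$, such that
\begin{equation}\label{eq:ultra2}
r_{\alpha+\beta}\le\max(r_\alpha,r_\beta)+c_0.
\end{equation}

Let $\fg_C\subseteq\fg(\bk)$ be the set of elements with components only in the roots of $C$. For $\alpha\in C$, projection identifies $\fg_C$ with $\fg_\alpha(E_\alpha)$. Define $F$-stable $\CO$-lattices
\begin{align*}
\fk&=\ft_c\oplus\bigoplus_C\{v\in\fg_C;\ 2\dep v\ge r_\alpha\},\\
\fk^+&=\ft_c\oplus\bigoplus_C\{v\in\fg_C;\ 2\dep v>r_\alpha\},\\
\fe&=\{v\in\fk^+;\ \xi(v)\in\varpi\CO\}.
\end{align*}

\begin{lemma}\label{lem:lattice}
If $R$ is large, then:
\begin{enumerate}
\item $[\fk,\fk]\subseteq p^2\fk^+$;
\item the lattices $\fk\cap\ft^\perp$ and $\fk^+\cap\ft^\perp$ are each other's annihilators in $\ft^\perp$, for the pairing $\xi([v,w])$ modulo $\varpi\CO$.
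\end{enumerate}
\end{lemma}

\begin{proof}
(1) We bound the brackets of components. Bracketing with $\ft_c$ raises depth by at least $c>2\val(p)$. If $\alpha+\beta$ is a root, then by \eqref{eq:ultra2} the bracket of components in $\fg_\alpha$ and $\fg_\beta$ has depth at least
\[
\tfrac12(r_\alpha+r_\beta)\ge\tfrac12r_{\alpha+\beta}+\tfrac12(R-c_0).
\]
The bracket of components in $\fg_\alpha$ and $\fg_{-\alpha}$ lies in $\ft$ and has depth at least $R$. These bounds suffice for large $R$.

(2) The space $\fg_C$ pairs nontrivially only with $\fg_{-C}$. For $v\in\fg_C$ and $w\in\fg_{-C}$ we have
\[
\xi([v,w])=\Tr_{E_\alpha/\bk}(\xi(H_\alpha)v_\alpha w_{-\alpha}).
\]
By \eqref{eq:trace}, $v$ annihilates the elements of $\fg_{-C}$ of depth $\ge\dep w$ if and only if $\dep v+\dep w>r_\alpha$. As $r_\alpha\in\val(E_\alpha^\times)$, for each $v\ne0$ there is an element $w$ of depth exactly $r_\alpha-\dep v$. Both assertions follow.
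\end{proof}

By the lemma, $[\fk,\fk^+]\subseteq\fe$. So $\fe$ is an ideal of $\fk$, and a Lie monomial of degree $n\ge3$ in elements of $\fk$ lies in $p^{2(n-2)}\fe$. The denominators in degree $n$ of the Campbell--Hausdorff series have $p$-adic order at most $(n-1)/(p-1)$, which is at most $2(n-2)$.

It follows that $\CK=\exp\fk$ is a group, that $\CE=\exp\fe$ is a normal subgroup, and that $\CK/\CE$ is $\fk/\fe$ with the product $v+w+\frac12[v,w]$. Put $V=\fk/\fk^+$ and $A=\ft_c/(\ft_c\cap\fe)$. The decomposition $\fg=\ft^\perp\oplus\ft$ identifies $\CK/\CE$ with the Heisenberg group $\BH=V\times A$, equivariantly for $F$ and $T^F$.

The form $\xi$ embeds $A$ in $\bk/\varpi\CO$. By Lemma \ref{lem:lattice}(2), the pairing on $V$ takes values in $\CO/\varpi\CO$, and it is a nondegenerate alternating $\Fb$-bilinear form. The summands $V_C$ have dimension at most one, and $V_C$ pairs only with $V_{-C}$. This gives (V1). It also gives (V2), because $\chi$ restricts to $\psi$ on $\CO_k/\varpi\CO_k$.

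The preimage of $V_+\times A$ in $\CK$ is a group containing $T^+$. So $\exp(v)t(h)$ lies in it if and only if $\exp(v)$ does. Hence this preimage is $\CJ$, and $t$ induces its projection to $A$. By \eqref{eq:trace}, the group $\CT=\exp(\ft_c\cap\fe)$ contains each $N_\alpha(E^\times_{\alpha,r_\alpha+})$. Thus $(\CK,\CE)$ is a local model, and $\BI=V_+\times0$.

Define an irreducible representation of $T^F\CK^F$ by
\[
\kappa_\theta(hs)=\theta(s)\,\omega(h)\,\omega(\Ad s)\qquad(h\in\CK^F,\ s\in T^F).
\]
This is well defined, because $T^F\cap\CK=(T^+)^F$ acts trivially on $V$. The variety $Z$ of the local model is $Z_1\times^{(T^+)^F}T^F$. So $H_j(Z)_\theta$ is $H_j(Z_1)[\chi]$, on which $s\in T^F$ acts by $\theta(s)\Ad(s)$. We apply Theorem \ref{thm:conc}(1), with $\sL$ trivial, and Theorem \ref{thm:loc}. They show that $H_i(X)_\theta=0$ for $i\ne n(\theta)$, and that
\begin{equation}\label{eq:wild}
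H_{n(\theta)}(X)_\theta\cong\cind_{T^F\CK^F}^{G^F}\kappa_{\theta\varepsilon}.
\end{equation}

\subsection{Intertwining}
Let $\fP=\{\eta\in\fg^*(k);\ \eta((\fk^+)^F)\subseteq\varpi\CO_k\}$. It is the direct sum of its part $\fP_\ft$ in $\ft^*$ and its part $\fP_\perp$ that vanishes on $\ft$. The lattice $\fP_\ft$ does not depend on $\theta$, and it is stable under $N_G(T)^F$.

\begin{lemma}\label{lem:hensel}
Every element of $\xi+\fP$ is $\CK^F$-conjugate to an element of $\xi+\fP_\ft$.
\end{lemma}

\begin{proof}
Consider the map
\[
(\fk\cap\ft^\perp)^F\times\fP_\ft\to\fP,\qquad(v,\eta)\mapsto e^{\ad^*v}(\xi+\eta)-\xi.
\]
Its linear part is $(v,\eta)\mapsto\ad^*(v)\xi+\eta$, which is an isomorphism of lattices by Lemma \ref{lem:lattice}(2). The remaining terms are
\[
\frac{\ad^*(v)^j(\ad^*(v)\xi)}{(j+1)!}\quad\text{and}\quad\frac{\ad^*(v)^j\eta}{j!}\qquad(j\ge1).
\]
By Lemma \ref{lem:lattice}(1), $\ad^*(v)\fP\subseteq p^2\fP$. So in bases of the lattices, these terms form a convergent power series whose coefficients are divisible by $p$. The map is therefore a linear isomorphism plus a contraction, and it is bijective.
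\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2}]
Let $\theta'$ be a second character satisfying our assumption, and mark the objects attached to it with a prime. Suppose that $g\in G^F$ intertwines $\kappa_{\theta'}$ with $\kappa_\theta$.

The group $\exp(\fk^+)^F$ acts in $\kappa_\theta$ by the character $\psi\circ\xi\circ\log$, and similarly for $\theta'$. Hence $\psi\circ\xi$ and $\psi\circ{}^g\xi'$ agree on $(\fk^+)^F\cap{}^g(\fk'^+)^F$. Equivalently, $\xi+\fP$ meets ${}^g(\xi'+\fP')$. By Lemma \ref{lem:hensel}, the double coset $\CK^Fg\,\CK'^F$ contains an element $n$ such that
\[
{}^n(\xi'+\eta')=\xi+\eta\quad\text{for some }\eta,\eta'\in\fP_\ft.
\]
For large $R$, neither $\xi+\eta$ nor $\xi'+\eta'$ vanishes on any $H_\alpha$. So both have stabilizer $T$. It follows that $n\in N_G(T)^F$ and ${}^n\xi'\in\xi+\fP_\ft$.

First take $\theta'=\theta$ and $\xi'=\xi$. Let $w$ be the image of $n$ in the Weyl group, and suppose that $w\ne1$. The fixed space of $w$ lies in a root hyperplane. So $H_\alpha=(1-w^{-1})H$ for some root $\alpha$ and some $H\in\ft(K)$, both depending only on $w$. Then
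\[
\xi(H_\alpha)=(\xi-{}^w\xi)(H)\in\fP_\ft(H)
\]
is bounded independently of $\theta$. This is impossible for large $R$. Hence $n\in T^F$.

So the intertwining of $\kappa_\theta$ is exactly $T^F\CK^F$. This group is open and compact modulo the center. Therefore $\cind_{T^F\CK^F}^{G^F}\kappa_\theta$ is irreducible and supercuspidal.

The representation $\kappa_\theta$ is canonically attached to $\theta$, so conjugate characters give isomorphic induced representations. Conversely, suppose that $\theta$ and $\theta'$ give isomorphic induced representations. Then some $g$ intertwines $\kappa_{\theta'}$ with $\kappa_\theta$. After conjugating $\theta'$ by the element $n$ found above, we may assume that $\xi'\in\xi+\fP_\ft$ and $g=1$. Then $\chi'=\chi$, $\CK'=\CK$ and $\kappa_{\theta'}\cong\kappa_\theta$. These two representations have the same irreducible restriction to $\CK^F$, and they differ by the character $\theta'/\theta$ of $T^F\CK^F/\CK^F$. Hence $\theta'=\theta$.

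Finally, $\varepsilon$ is trivial on $(T^+)^F$ and depends only on the numbers $r_\alpha$. So $\theta\mapsto\theta\varepsilon$ is an $N_G(T)^F$-equivariant involution on the set of characters under consideration. The theorem now follows from \eqref{eq:wild}.
\end{proof}

\end{document}
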